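# Parabolic frequency at infinity and Ricci flow through singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper proves backwards uniqueness for noncompact Ricci flows through arbitrary singularities, in every dimension. If the flow has bounded curvature on an end which does not narrow too quickly, then the final metric on that end determines the initial manifold up to covering. No curvature decay is required, and nothing is assumed about the singularities. The proof rests on a monotonicity formula for a parabolic frequency centered at infinity. The condition on the end is sharp: on the cusp $dr^2+r^{-2a}dx^2$, the final metric determines the flow exactly when $a\le 1$.

## 1. Introduction

A frequency function measures how fast a solution of a partial differential equation grows or decays. Frequencies were introduced for harmonic functions by Almgren [A], and for the heat equation by Poon [P]; see [CM] for general manifolds. Baldauf-Kim [BK] defined a frequency along the Ricci flow, weighted by a conjugate heat kernel. They proved its monotonicity under an upper bound on the Bakry-Émery tensor and deduced backwards uniqueness for the heat equation. Backwards uniqueness for the Ricci flow itself, among complete solutions of bounded curvature, is due to Kotschwar [K1, K4].

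These results need control of the geometry everywhere, so they stop before the first singular time. They leave open whether a singularity can destroy information. For mean curvature flow, Daniels-Holgate and Hershkovits [DH] showed that asymptotically conical singularities do not. For Ricci flow in high dimensions the singularities are unclassified, and the continuation through them is not expected to be unique [AK]. This paper shows that on a noncompact manifold the singularities can be bypassed, by moving the center of the frequency to infinity.

Let $g(t)$, $t\in[0,T]$, be a smooth family of metrics on a connected manifold $\Omega$. Call $\Omega$ *admissible* if there are a constant $\Lambda$ and a smooth, time-independent function $r:\Omega\to(1,\infty)$ such that, at every time, the sets $\{r\ge c\}$ with $c>1$ are complete and

$$\Lambda^{-1}\le|\nabla r|\le\Lambda,\qquad |\nabla^2r|+|\nabla^3r|\le\Lambda,\tag{1.1}$$

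$$\mathrm{Hess}_r\ \ge\ -\frac1r\left(|\nabla r|^2g-dr\otimes dr\right).\tag{1.2}$$

The manifold $\Omega$ is typically incomplete, and no boundary condition is imposed at $r=1$. Every convex function satisfies (1.2). Thus half-spaces, the ends of cones, hyperbolic funnels, and the ends of $N\times\mathbb R^k$ for any closed Ricci flow $N$ are admissible. An error $O(r^{-1-\epsilon})$ in (1.2) is harmless near infinity (Lemma 4.1).

**Theorem 1.3** (Backwards uniqueness on an end). *Let $g(t)$ and $\tilde g(t)$ be Ricci flows of bounded curvature on $\Omega\times[0,T]$, and suppose that $\Omega$ is admissible for $g(t)$. If $g(T)=\tilde g(T)$, then $g(t)=\tilde g(t)$ for all $t\in[0,T]$.*

Let $(M,g(0))$ be complete and connected, with bounded curvature. A *flow through singularities* starting from $M$ will mean any Ricci flow spacetime over $[0,T]$ which agrees for a short time with Shi's solution [S]. Following Kleiner-Lott [KL], a Ricci flow spacetime is a manifold with a time function, a time vector field $\partial_t$, and metrics on the time slices satisfying $\mathcal L_{\partial_t}g=-2\mathrm{Ric}$. The slices may be incomplete and may change topology.

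An open set $\Omega\subset M$ is *regular* if the integral curves of $\partial_t$ starting in $\Omega$ exist until time $T$, with uniformly bounded curvature. These curves identify $\Omega$ with an open subset of every slice.

**Theorem 1.4** (Backwards uniqueness through singularities). *Consider two flows through singularities, starting from $(M,g(0))$ and $(\tilde M,\tilde g(0))$. Let $\Omega\subset M$ and $\tilde\Omega\subset\tilde M$ be regular, and let $\Omega$ be admissible. If $(\Omega,g(T))$ and $(\tilde\Omega,\tilde g(T))$ are isometric, then the initial manifolds have isometric universal covers.*

*The same holds for the components of the time-$t$ slices containing $\Omega$ and $\tilde\Omega$, at every $t\in(0,T]$ at which these components are complete.*

The final slice therefore remembers even those parts of the manifold which have pinched off and disappeared. Covers are unavoidable, since a manifold and its cover can have isometric ends.

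For asymptotically conical initial data, the hypotheses hold automatically at the first singular time. A complete metric is *asymptotically conical* if, outside a compact set, $|\nabla_0^k(g-g_0)|=O(r^{-k-\epsilon})$ for $k\le3$ and some $\epsilon>0$. Here $g_0=dr^2+r^2g_N$ is a cone over a closed manifold. Asymptotically flat and ALE metrics are examples.

**Corollary 1.5** (The first singular time). *Let $g(t)$ and $\tilde g(t)$, $t\in[0,T)$, be complete Ricci flows on connected manifolds, with asymptotically conical initial metrics and bounded curvature on compact time intervals. Outside compact sets, both flows have bounded curvature and converge smoothly as $t\to T<\infty$. If the limits are isometric after enlarging these compact sets, then the initial metrics have isometric universal covers.*

The constant in (1.2) is optimal, for the Ricci flow itself and not only for the method.

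**Theorem 1.6** (Sharpness). *Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow of bounded curvature on $\mathbb R^2$. Suppose that $g(0)$ is rotationally symmetric and equals $dr^2+r^{-2a}dx^2$, $x\in\mathbb R/2\pi\mathbb Z$, outside a compact set.*

*(i) If $a\le1$, then every Ricci flow of bounded curvature which is defined near infinity and equals $g$ at time $T$ equals $g$ near infinity at all times.*

*(ii) If $a>1$, then there is a Ricci flow of bounded curvature, defined near infinity, which equals $g$ at times $0$ and $T$ but differs from $g$ in every neighborhood of infinity.*

In other words, the cusp remembers its past exactly when its area is infinite. Products with flat tori give examples in all dimensions.

The prototype of Theorem 1.3 is the theorem of Escauriaza-Seregin-Šverák [ESS] for exterior domains and half-spaces in $\mathbb R^n$. The closest results for Ricci flow are those of Kotschwar-Wang [KW] on asymptotically conical shrinking solitons, and of Kotschwar [K5] on flows with quadratic curvature decay whose final metric is a cone. Those proofs first establish Gaussian decay and then apply a Carleman inequality with a growing weight.

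The product form of the weight below is taken from [ESS], and the reduction to a PDE-ODE system from [K1]. The new ingredient is a bounded weight, equal to about $r^2\log(R/r)$ for $r<R$. It makes a preliminary decay estimate unnecessary, which is what allows arbitrary final metrics and nondecaying curvature. It also reaches the exact threshold $a=1$. The same exponent is critical in the control theory of the heat equation with potential $|x|^{2a}$; see [DM].

This paper does not settle backwards uniqueness through singularities on closed manifolds. There the heat equation is null controllable from any open set [LR], so a proof would have to use the flow inside the singular region.

Section 2 defines the frequency and proves the monotonicity formula, and Section 3 applies it to parabolic systems. Section 4 proves Theorems 1.3 and 1.4 and Corollary 1.5. Section 5 proves Theorem 1.6. Appendix A shows that, for the heat equation, bounded geometry is no substitute for (1.2).

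## 2. The heat operator

In this section and the next, $\Omega$ is admissible for a family of metrics satisfying

$$|\mathrm{Rm}|+|\partial_tg|+|\nabla\partial_tg|\le\Lambda.\tag{2.1}$$

In this section, $C$ denotes constants depending only on $\Lambda$, the dimension, and the type of the tensors involved.

Fix a smooth function $\xi:\mathbb R\to[0,\infty)$ with $0\le\xi'\le1$, such that $\xi(x)=0$ for $x\le-1$ and $\xi(x)=x$ for $x\ge1$. Given $c>1$ and parameters $\mu,R\ge1$, set

$$q(s)=\xi\big(\log(R/s)\big),\qquad \varphi(s)=\int_c^s\sigma\,q(\sigma)\,d\sigma,\qquad \theta(t)=e^{-\mu T}(e^{\mu t}-1).$$

The function $\varphi$ is nondecreasing and bounded, and

$$-1\le sq'\le0,\qquad s^2|q''|\le C,\qquad 0\le\theta\le1,\qquad \theta'\ge\mu\theta,\qquad\theta''=\mu\theta'.\tag{2.2}$$

Moreover, locally uniformly in $s$,

$$\varphi(s)=\tfrac12(s^2-c^2)\log R+O(1)\qquad\text{as }R\to\infty.\tag{2.3}$$

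On $\{r\ge c\}$, define

$$\Phi=\theta(t)\varphi(r),\qquad W=\partial_t\Phi+|\nabla\Phi|^2.$$

Let $\epsilon>0$. Since $\theta'\ge\mu e^{-\mu T}$, it follows from (2.3) that, for all sufficiently large $R$,

$$\partial_t\Phi\ge\mu\qquad\text{on }\{r\ge c+\epsilon\}.\tag{2.4}$$

Assume (2.4) from now on. In particular, $W\ge1$ on this set.

The next lemma takes the place of the Bakry-Émery bound in [BK].

**Lemma 2.5.** *Let $b=\theta\,q(r)|\nabla r|^2$ and $m=\Delta\Phi+2b$. On $\{r\ge c+\epsilon\}$,*

$$\mathrm{Hess}_\Phi\ge-(b+C)g,\tag{2.6}$$

$$\partial_tW+2\langle\nabla\Phi,\nabla W\rangle-4bW\ge(\mu-C)W,\tag{2.7}$$

$$b^2+|\nabla m|^2\le CW.\tag{2.8}$$

*Proof.* Since $\varphi'=rq$ and $\varphi''=q+rq'\ge q-1$, assumption (1.2) gives

$$\mathrm{Hess}_{\varphi(r)}\ge q\left(2\,dr\otimes dr-|\nabla r|^2g\right)-dr\otimes dr.$$

This implies (2.6). As $\nabla\Phi$ is parallel to $\nabla r$, it also implies

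$$\mathrm{Hess}_\Phi(\nabla\Phi,\nabla\Phi)\ge(b-C)|\nabla\Phi|^2.$$

Let $P=\langle\nabla\Phi,\nabla\partial_t\Phi\rangle=\theta\theta'r^2q^2|\nabla r|^2$. By (2.2), $P\ge\mu|\nabla\Phi|^2$ and $\partial_t^2\Phi=\mu\,\partial_t\Phi$. Using the bound on $\partial_tg$,

$$\begin{aligned}\partial_tW+2\langle\nabla\Phi,\nabla W\rangle&\ge\mu\,\partial_t\Phi+4P+4\,\mathrm{Hess}_\Phi(\nabla\Phi,\nabla\Phi)-C|\nabla\Phi|^2\\&\ge\mu\,\partial_t\Phi+4P+(4b-C)|\nabla\Phi|^2.\end{aligned}\tag{2.9}$$

Integration by parts gives $\varphi\le\frac12r^2q+\frac14r^2$. Treating the cases $q\ge1$ and $q\le1$ separately shows that $q\varphi\le\frac34r^2q^2+\varphi$. Therefore

$$4b\,\partial_t\Phi=4\theta\theta'|\nabla r|^2q\varphi\le3P+C\,\partial_t\Phi.$$

Subtracting $4bW$ from (2.9) thus leaves at least $(\mu-C)\partial_t\Phi+P-C|\nabla\Phi|^2$, which proves (2.7).

Finally, $|\varphi'|+|\varphi''|+|\varphi'''|\le C(rq+1)$ and $|q'|\le 1$. By (1.1),

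$$b+|\nabla m|\le C\theta(rq+1)\le C(|\nabla\Phi|+1),$$

and (2.8) follows because $W\ge1$. ∎

Let $X$ be a smooth tensor field supported in a compact subset of $\{r\ge c+\epsilon\}\times[0,T]$. Write $v=e^\Phi X$ and define

$$I(t)=\int|v|^2\,dV,\qquad D(t)=\int\left(W|v|^2-|\nabla v|^2\right)dV,\qquad E(t)=\int\left(W|v|^2+|\nabla v|^2\right)dV.$$

Up to $O(I)$ and a term involving $(\partial_t-\Delta)X$, the derivative of $I$ is $2D$. So $D/I$ is the *parabolic frequency* for the weight $e^{2\Phi}$, and this weight concentrates at infinity as $R\to\infty$. Only the numerator of the frequency will be needed.

**Theorem 2.10** (Monotonicity). *There is a constant $\mu_0$, independent of $c$, $\epsilon$ and $R$, such that for $\mu\ge\mu_0$,*

$$\frac{d}{dt}\left(e^{-\mu t/2}D\right)\ \ge\ e^{-\mu t/2}\left(\frac\mu4E-\int e^{2\Phi}|(\partial_t-\Delta)X|^2\,dV\right).$$

*Proof.* Set $f=e^\Phi(\partial_t-\Delta)X$ and

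$$Lv=\Delta v+Wv,\qquad Av=\partial_tv+2\nabla_{\nabla\Phi}v+mv.$$

Expanding $f$ in terms of $v$ gives $Av=Lv+f+2bv$. Completing the square and applying (2.8),

$$2\int\langle Lv,Av\rangle\ \ge\ -\frac12\int|f+2bv|^2\ \ge\ -\int|f|^2-CE.\tag{2.11}$$

The left side is now computed term by term, with $O(E)$ denoting a quantity bounded by $CE$. Differentiating $D$ gives

$$2\int\langle Lv,\partial_tv\rangle=D'-\int(\partial_tW)|v|^2+O(E).$$

The error comes from the time derivatives of the metric, connection and volume form, and is controlled by (2.1). Integration by parts gives

$$\begin{aligned}4\int\langle Lv,\nabla_{\nabla\Phi}v\rangle=\int\Big(&-4\,\mathrm{Hess}_\Phi(\nabla v,\nabla v)+2\Delta\Phi\left(|\nabla v|^2-W|v|^2\right)\\&-2\langle\nabla\Phi,\nabla W\rangle|v|^2\Big)+O(E).\end{aligned}$$

Here the error comes from commuting two derivatives of $v$, and its integrand is at most $C|\nabla\Phi||v||\nabla v|$. Lastly, by (2.8),

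$$2\int m\langle Lv,v\rangle=-2\int m\left(|\nabla v|^2-W|v|^2\right)+O(E).$$

Adding these three identities cancels $\Delta\Phi$ and yields

$$\begin{aligned}D'=2\int\langle Lv,Av\rangle&+4\int(\mathrm{Hess}_\Phi+bg)(\nabla v,\nabla v)\\&+\int\left(\partial_tW+2\langle\nabla\Phi,\nabla W\rangle-4bW\right)|v|^2+O(E).\end{aligned}$$

By (2.6), (2.7) and (2.11),

$$D'\ge\mu\int W|v|^2-CE-\int|f|^2=\frac\mu2D+\left(\frac\mu2-C\right)E-\int|f|^2.$$

The theorem follows with $\mu_0=4C$. ∎

## 3. More general parabolic systems

The term $\frac\mu4E$ in Theorem 2.10 absorbs lower order terms, and also allows coupling to an ordinary differential inequality.

**Theorem 3.1.** *Let $\Omega$ be admissible and assume (2.1). Let $X$ and $Y$ be smooth sections of direct sums of tensor bundles over $\Omega\times[0,T]$, with $X$, $\nabla X$ and $Y$ bounded. Suppose that, for some constant $C_0$,*

$$|(\partial_t-\Delta)X|+|\partial_tY|\le C_0\left(|X|+|\nabla X|+|Y|\right).\tag{3.2}$$

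*If $X$ and $Y$ vanish at time $T$, then they vanish identically.*

*Proof.* Fix $c>1$. It suffices to prove vanishing on $\{r>c\}\times(0,T]$.

The first step makes $X$ and $Y$ integrable. Choose a smooth positive function $\omega(r)$ which equals $r-1$ near $r=1$ and equals $1$ for $r\ge c$. By (1.1) and (2.1), the metric $\hat g=\omega^{-2}g(T)$ on $\Omega$ is complete with bounded curvature. Such a metric admits a smooth function $\varrho$, comparable to one plus the distance from a point, with bounded gradient and Hessian [T]. On $\{r\ge c\}$ these bounds hold for every $g(t)$, by (2.1). Volume comparison shows that $e^{-2B\varrho}$ is integrable on this set for large $B$.

Replace $X$ and $Y$ by $e^{-B\varrho}X$ and $e^{-B\varrho}Y$. On $\{r\ge c\}$, inequality (3.2) persists with a new constant, and now $|X|+|\nabla X|+|Y|\le Ce^{-B\varrho}$.

Let $\eta(r)$ be a cutoff function which vanishes for $r\le c+\epsilon$ and equals $1$ for $r\ge c+2\epsilon$. Set $Z=\eta X$ and $V=\eta Y$. Then

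$$|(\partial_t-\Delta)Z|^2+|\partial_tV|^2\le C_1\left(|Z|^2+|\nabla Z|^2+|V|^2\right)+C_\epsilon\,\mathbf 1_{\{c+\epsilon\le r\le c+2\epsilon\}}\,e^{-2B\varrho},\tag{3.3}$$

where $C_1$ does not depend on $\epsilon$. Fix a large $\mu\ge\mu_0$ with $\mu\ge12(C_1+1)$, independently of $\epsilon$. Take $R$ large enough for (2.4), and write

$$d\nu=e^{2\Phi-\mu t/2}\,dV\,dt.$$

Let $\chi$ be a compactly supported cutoff equal to $1$ near $0$. Apply Theorem 2.10 to $Z_k=\chi(\varrho/k)Z$ and integrate over $[0,T]$. At the final time, $D(T)=0$. At the initial time $\Phi=0$, so $-D(0)\le\int|\nabla Z_k(0)|^2\,dV$. With $v=e^\Phi Z_k$, there is also the pointwise bound

$$e^{2\Phi}\left(|Z_k|^2+|\nabla Z_k|^2\right)\le3\left(W|v|^2+|\nabla v|^2\right).$$

Since $\Phi$ is bounded, dominated convergence allows $k\to\infty$ and gives

$$\frac\mu{12}\int\left(|Z|^2+|\nabla Z|^2\right)d\nu\le\int|\nabla Z(0)|^2\,dV+\int|(\partial_t-\Delta)Z|^2\,d\nu.\tag{3.4}$$

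For the other component, (2.1) and (2.4) imply that, for large $\mu$,

$$\partial_t\left(e^{2\Phi-\mu t/2}|V|^2\,dV\right)\ge e^{2\Phi-\mu t/2}\left(\mu|V|^2-|\partial_tV|^2\right)dV.$$

Integrating and using $V(T)=0$ gives

$$\mu\int|V|^2\,d\nu\le\int|\partial_tV|^2\,d\nu.\tag{3.5}$$

Add (3.4) and (3.5), and apply (3.3). All integrals are finite, so the terms with coefficient $C_1$ can be absorbed. On $\{c\le r\le c+2\epsilon\}$ the weight satisfies $\Phi\le\varphi(c+2\epsilon)$. By (2.3),

$$\int\left(|Z|^2+|V|^2\right)d\nu\le C'R^{\,\delta},\qquad\delta=(c+2\epsilon)^2-c^2,$$

with $C'$ independent of $R$.

On the other hand, (2.3) shows that on compact sets $e^{2\Phi}$ is comparable to $R^{\,\theta(t)(r^2-c^2)}$, uniformly in $R$. Letting $R\to\infty$ forces $Z=V=0$ wherever $\theta(t)(r^2-c^2)>\delta$. The function $\theta$ does not depend on $\epsilon$ and is positive for $t>0$, so letting $\epsilon\to0$ completes the proof. ∎

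Taking $\Omega=\{x_1>1\}\subset\mathbb R^n$, $r=x_1$ and $Y=0$ recovers the half-space theorem of [ESS] for bounded solutions with bounded gradient.

## 4. The Ricci flow

*Proof of Theorem 1.3.* Fix $c>1$ and $t_0\in(0,T)$, and work on $\{r>c\}\times[t_0,T]$. Each component of $\{r>c\}$ is admissible, with function $r/c$.

The metrics $g(t)$ and $\tilde g(t)$ are uniformly equivalent, because they have bounded curvature and agree at time $T$. By (1.1) and completeness, balls of a fixed radius centered in $\{r>c\}$ are relatively compact in $\Omega$. Shi's local estimates [S] therefore bound every covariant derivative of the curvature of either flow. In particular, (2.1) holds.

Following [K1], set $A=\nabla-\tilde\nabla$ and

$$X=(\mathrm{Rm}-\widetilde{\mathrm{Rm}})\oplus(\nabla\mathrm{Rm}-\tilde\nabla\widetilde{\mathrm{Rm}}),\qquad Y=(g-\tilde g)\oplus A\oplus\nabla A.$$

The evolution equations of $X$ and $Y$ are computed pointwise in [K1, §2]. They imply (3.2) wherever the two metrics are uniformly equivalent and $A$, $\nabla A$, and the two curvature tensors with their first three derivatives are bounded.

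The tensors $A$ and $\nabla A$ vanish at time $T$. The evolution equation of the Christoffel symbols gives $|\partial_tA|\le C$, and then $|\partial_t\nabla A|\le C(1+|A|)$. Hence both are bounded, and so are $X$, $\nabla X$ and $Y$.

Theorem 3.1 now gives $g=\tilde g$ on $\{r>c\}\times[t_0,T]$. Let $c\to1$ and $t_0\to0$. ∎

*Proof of Theorem 1.4.* Pull $\tilde g(t)$ back to $\Omega$ by the isometry given at time $T$. By Theorem 1.3, this map is an isometry at every time.

Every smooth Ricci flow, complete or not, is real-analytic in normal coordinates at positive times [K2]. An isometry between connected open subsets of complete, simply connected, real-analytic Riemannian manifolds extends to a global isometry [KN, Ch. VI, Cor. 6.4]. Lifting a small ball of $\Omega$ to the universal covers proves the second assertion.

For the first assertion, choose $t_0>0$ so small that both flows are complete with bounded curvature on $[0,t_0]$. Their lifts to the universal covers are isometric at time $t_0$. Two complete Ricci flows of bounded curvature which agree at the final time agree throughout [K1, Thm. 1]. So the lifts are isometric at time $0$. ∎

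The next two results make admissibility easy to check.

**Lemma 4.1.** *Suppose that $r$ satisfies the conditions for admissibility, with (1.2) replaced by*

$$\mathrm{Hess}_r\ge-\frac1r\left(|\nabla r|^2g-dr\otimes dr\right)-Cr^{-1-\epsilon}g\tag{4.2}$$

*for some $\epsilon\in(0,1]$. Then, for large $r_1$, the components of $\{r>r_1\}$ are admissible.*

*Proof.* Let $\delta=\epsilon/2$, $F=r-r^{1-\delta}$ and $\Pi=|\nabla r|^2g-dr\otimes dr$. Note that $\Pi\ge0$, and that

$$F''=\delta(1-\delta)r^{-1-\delta},\qquad F'-F/r=\delta r^{-\delta}.$$

For large $r$ and some $c_0>0$, it follows that

$$\begin{aligned}F\,\mathrm{Hess}_F+|\nabla F|^2g-dF\otimes dF&\ge FF''\,dr\otimes dr+F'(F'-F/r)\,\Pi-Cr^{-\epsilon}g\\&\ge\left(c_0r^{-\delta}|\nabla r|^2-Cr^{-\epsilon}\right)g\ \ge\ 0.\end{aligned}$$

Hence $F(r)/F(r_1)$ satisfies (1.2), and it inherits the other conditions from $r$. ∎

**Proposition 4.3.** *Let $g(t)$, $t\in[0,T]$, be a Ricci flow of bounded curvature on an end exhausted by a proper function $r$. Suppose that (1.1) and (4.2) hold at time $0$, together with $|\mathrm{Rm}|\le Cr^{-2}$ and $|\nabla\mathrm{Rm}|\le C$. Then a neighborhood of infinity is admissible.*

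*Proof.* All estimates below are for large $r$. Shi's estimates with an initial derivative bound [MT, Thm. 3.29] give $|\nabla\mathrm{Rm}|\le C$ and $|\nabla^2\mathrm{Rm}|\le Ct^{-1/2}$. Integrating the evolution of the connection and of its derivative shows that (1.1) holds at all times.

The function $|\mathrm{Rm}|^2$ is a bounded subsolution of $\partial_t-\Delta-C$. For large $B$ and every $\delta>0$, the function $e^{Bt}(Br^{-4}+\delta r)$ is a supersolution which dominates it initially, on a fixed level set of $r$, and near infinity. Applying the maximum principle and letting $\delta\to0$ gives $|\mathrm{Rm}|\le Cr^{-2}$.

The local first derivative estimate [H, Thm. 13.1], on unit balls, now improves to $|\nabla\mathrm{Rm}|\le Cr^{-2}t^{-1/2}$. Thus the metric and the connection at time $t$ differ from those at time $0$ by $O(r^{-2})$. So (4.2) holds at all times, and Lemma 4.1 applies. ∎

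*Proof of Corollary 1.5.* The initial metrics have injectivity radius bounded below and curvature tending to zero at infinity. For such data, Chau-Tam-Yu [CTY, Thm. 1.1] proved that the curvature stays uniformly bounded outside a compact set, up to any finite singular time. Shi's estimates then give smooth convergence outside a slightly larger compact set.

An asymptotically conical metric satisfies $\mathrm{Hess}_r\ge-Cr^{-1-\epsilon}g$ and the other hypotheses of Proposition 4.3. Hence Theorem 1.4 applies, with $\Omega$ a component of $\{r>r_1\}$ for large $r_1$. ∎

## 5. Cusps of finite area

This section proves Theorem 1.6. On the cusp, $\mathrm{Hess}_r=-\frac ar(g-dr\otimes dr)$ and $|\mathrm{Rm}|=O(r^{-2})$. So part (i) follows from Proposition 4.3 and Theorem 1.3.

Part (ii) is proved by solving a Cauchy problem with data at spatial infinity. It is a nonlinear version of Tychonoff's construction for the heat equation.

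*Proof of Theorem 1.6(ii).* By uniqueness [CZ], the flow remains rotationally symmetric. In the conformal coordinate $y=r^{1+a}/(1+a)$, it has the form

$$g(t)=u(y,t)(dx^2+dy^2),\qquad\partial_tu=\Delta_0\log u,$$

where $\Delta_0=\partial_x^2+\partial_y^2$. The initial value $u(y,0)$ is a constant multiple of $y^{-\beta}$, with $\beta=2a/(1+a)\in(1,2)$.

A complete Ricci flow of bounded curvature is real-analytic in $t\in(0,T)$, with values in the bounded tensors under the supremum norm of $g(0)$ [K3]. Fix a compact interval $J\subset(0,T)$ and set $h=y^\beta u$. Then

$$|\partial_t^lh|\le C^{l+1}l!\qquad\text{for }t\in J,\ l\ge0.\tag{5.1}$$

The metric $\tilde g=e^wg$ solves the Ricci flow if and only if

$$\Delta_0w=y^{-\beta}\,\partial_t\big(h(e^w-1)\big).\tag{5.2}$$

This equation will be solved by contraction in a Banach algebra of series. Set

$$\gamma=\frac{\beta-1}2,\qquad\sigma=1+\gamma,\qquad\kappa_k=\max\{|k|,1\},\qquad a_{jl}=\left(\frac{j!}{(j+l)!}\right)^{\sigma},$$

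and let $y_0$ be large. Consider arrays $w=(w_{jk})$, indexed by $j\ge0$ and $k\in\mathbb Z$, of functions of $(y,t)\in[y_0,\infty)\times\mathbb R$. The entries are required to vanish for $t\notin J$, to have continuous $t$-derivatives of all orders, and to satisfy $w_{j,-k}=\overline{w_{jk}}$. Let $\mathcal A$ be the Banach space of such arrays with finite norm

$$\|w\|=\sum_{j,k,l}a_{jl}\,\sup_{y,t}\ (y/y_0)^{j\gamma}\,e^{\kappa_k(y-y_0)}\,|\partial_t^lw_{jk}|.$$

An array represents the real function $\sum_{j,k}w_{jk}e^{ikx}$. Arrays are multiplied by convolution in $(j,k)$, which corresponds to the product of functions.

Let $j=j_1+j_2$ and $l=l_1+l_2$. Vandermonde's identity gives $\binom{j+l}{l}\ge\binom{j_1+l_1}{l_1}\binom{j_2+l_2}{l_2}$. Since $a_{jl}=\big(l!\binom{j+l}{l}\big)^{-\sigma}$ and $\sigma\ge1$, it follows that

$$\binom{l}{l_1}a_{jl}\le a_{j_1l_1}a_{j_2l_2}.$$

Also $\kappa_{k_1+k_2}\le\kappa_{k_1}+\kappa_{k_2}$, so the Leibniz rule shows that $\mathcal A$ is a Banach algebra. The same computation bounds the norm of multiplication by $h$ by $\sum_l(l!)^{-\sigma}\sup|\partial_t^lh|$. By (5.1) and $\sigma>1$, this is finite and bounded independently of $y_0$.

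Next, a right inverse of $\partial_y^2-k^2$ is given by

$$G_kf(y)=\int_y^\infty\frac{\sinh k(s-y)}{k}\,f(s)\,ds,$$

where the kernel is $s-y$ when $k=0$. The kernel is at most $e^{\kappa_k(s-y)}\min\{s-y,1\}$, and hence at most $e^{\kappa_k(s-y)}(s-y)^\gamma$. If $|f(s)|\le e^{-\kappa_ks}s^{-j\gamma-\beta}$, then

$$\begin{aligned}|G_kf(y)|&\le e^{-\kappa_ky}\int_y^\infty(s-y)^\gamma s^{-j\gamma-\beta}\,ds\\&=\mathrm B\big(\sigma,(j+1)\gamma\big)\,e^{-\kappa_ky}y^{-(j+1)\gamma}\ \le\ \frac{C}{(j+1)^{\sigma}}\,e^{-\kappa_ky}y^{-(j+1)\gamma},\end{aligned}\tag{5.3}$$

where $\mathrm B$ is the Beta function. Define an operator on arrays by

$$(\mathcal Gf)_{0k}=0,\qquad(\mathcal Gf)_{j+1,k}=G_k\left(y^{-\beta}\partial_tf_{jk}\right).$$

Since $a_{j+1,l}=(j+1)^\sigma a_{j,l+1}$, the gain in (5.3) exactly pays for the time derivative. Therefore

$$\|\mathcal Gf\|\le Cy_0^{-\gamma}\|f\|.\tag{5.4}$$

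Choose a nonzero smooth function $\zeta(t)$, supported in $J$, of Gevrey order strictly between $1$ and $\sigma$. Regard the harmonic function $w^0=\zeta(t)e^{-(y-y_0)}\cos x$ as an array concentrated at $j=0$. Its norm is finite and independent of $y_0$, so after scaling $\zeta$ it is at most $\frac12$. By (5.4), for large $y_0$ the map

$$w\longmapsto w^0+\mathcal G\big(h(e^w-1)\big)$$

is a contraction of the closed unit ball of $\mathcal A$. Let $w$ be its fixed point.

For $y\ge2y_0$, the factor $2^{-j\gamma}$ dominates every power of $j$. So the series representing $w$ and $h(e^w-1)$ converge uniformly there, together with each of their $t$-derivatives, and (5.2) holds in the sense of distributions. Elliptic regularity in $(x,y)$, applied repeatedly to the $t$-derivatives of (5.2), shows that $w$ is smooth for $y>2y_0$.

Hence $\tilde g=e^wg$ is a Ricci flow near infinity which equals $g$ for $t\notin J$. Its scalar curvature differs from that of $g$ by $\partial_tw$, and so is bounded. Finally, the $j=0$ part of $w$ is $w^0$, so

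$$e^{y-y_0}w=\zeta(t)\cos x+O(y^{-\gamma}).$$

Thus $\tilde g\ne g$ in every neighborhood of infinity. ∎

## Appendix A. A noncollapsed end

The cusps in Theorem 1.6 are collapsed. The following example shows that, for the heat equation, the same threshold occurs on ends of bounded geometry.

Let $\Gamma\subset\mathbb R^2$ be the lattice of points $(i+j\sqrt2,\ i-j\sqrt2)$ with $i,j\in\mathbb Z$. For $a>0$, give $(1,\infty)\times\mathbb R^2/\Gamma$ the static metric

$$g=dr^2+r^{-2a}dx_1^2+r^{2a}dx_2^2.$$

Its curvature is $O(r^{-2})$. A nonzero lattice vector satisfies $|x_1x_2|\ge1$, so its length is at least $\sqrt2$ in every cross section. The injectivity radius is therefore bounded below for $r\ge2$. The nonzero eigenvalues of $\mathrm{Hess}_r$ are $\pm a/r$, so Theorem 3.1 applies when $a\le1$.

**Proposition A.1.** *If $a>1$, then this end carries a bounded, nonzero solution of the heat equation which vanishes near $t=0$ and near $t=T$.*

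*Proof.* Choose $k=(k_1,k_2)$ with $k_1\ge1$ such that $\cos(k\cdot x)$ is $\Gamma$-periodic. The function $w(r,t)\cos(k\cdot x)$ solves the heat equation if

$$\partial_tw=\partial_r^2w-Qw,\qquad Q=k_1^2r^{2a}+k_2^2r^{-2a}.$$

Let $\psi>0$ be the decaying solution of $\psi''=Q\psi$. Since $Q\ge s^{2a}$ on $[s,\infty)$, comparison with an exponential gives $\psi'(s)\le-s^a\psi(s)$. Consequently $\psi(z)^2/\psi(s)^2\le(z/s)^{-2s^{a+1}}$ for $z\ge s$.

Set $\delta=(a-1)/2$ and $\eta=\delta/(a+1)$. For $m\ge0$ and $s\ge1$,

$$\psi(s)^{-2}\int_s^\infty\psi(z)^2z^{-m}\,dz\le\frac{s^{1-m}}{m+s^{a+1}}\le(m+1)^{-\eta}s^{-1-m-\delta}.\tag{A.2}$$

Define $p_0=1$ and

$$p_{j+1}(r)=\int_r^\infty\psi(s)^{-2}\int_s^\infty\psi(z)^2p_j(z)\,dz\,ds.$$

Then $(\partial_r^2-Q)(\psi p_{j+1})=\psi p_j$. Applying (A.2) inductively, with $m=j\delta$, gives

$$0\le p_j\le C^j(j!)^{-1-\eta}r^{-j\delta}.$$

Choose a nonzero $\zeta\in C_c^\infty(0,T)$ of Gevrey order $1+\eta/2$. The series

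$$w=\psi\sum_{j\ge0}\zeta^{(j)}(t)\,p_j(r)$$

converges uniformly, as do its $t$-derivatives. It solves the equation, hence is smooth, and it vanishes for $t$ outside the support of $\zeta$. It is nonzero because $w/\psi\to\zeta(t)$ as $r\to\infty$. ∎
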